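\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\uR}{\underline{R}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uN}{\underline{\mathcal{N}}}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Br}{Bar}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
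\numberwithin{equation}{section}

\title[The Optimal Stable Range in Odd Dimensions]{The Optimal Homological Stability Range For Moduli Spaces of Odd Dimensional Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 4$ and let $W_{g,1}$ be $\#^{g}(S^{n}\times S^{n+1})$ with an open disk removed. We show that the $k$th integral homology group of the pair $(\BDiff(W_{g,1})^{\partial},\BDiff(W_{g-1,1})^{\partial})$ vanishes for $3k<2g-2$, and that neither the slope nor the constant of this range can be improved. After inverting $2$ the group vanishes for $k<g$. Both vanishing results remain true after boundary connected sum with any $3$-connected manifold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Galatius and Randal-Williams \cite{GRW} proved homological stability, in a range of slope $\frac12$, for diffeomorphism groups of simply connected manifolds of dimension $2n\geq 6$ under connected sum with $S^n\times S^n$. Perlmutter \cite{Pe13} found the counterpart in odd dimensions. Write
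$$W_{g,1}=\#^{g}(S^{n}\times S^{n+1})-\operatorname{int}(D^{2n+1}).$$
His theorem says that for $n\geq4$ the stabilization map
$$s_g:\BDiff(W_{g,1})^{\partial}\longrightarrow \BDiff(W_{g+1,1})^{\partial}$$
is an isomorphism on $H_k(-;\Z)$ for $k\leq\frac12(g-3)$. He conjectured that this range persists after connected sum with a closed $(n-1)$-connected manifold. In \cite{Pe16} he treated all $3$-connected manifolds, in the range $2k\leq g-4$. In even dimensions the slope has since been improved in many cases by Sierra \cite{Si}. For $s_g$ we know of no earlier range of slope greater than $\frac12$.

We determine the best linear range.

\begin{theorem}\label{thm: main}
Let $n\geq4$, let $M$ be a compact, smooth, $3$-connected manifold of dimension $2n+1$ with non-empty boundary, and put $M_g=M\natural W_{g,1}$. For $g\geq 1$ the following hold.
\begin{enumerate}
\item[(a)] $H_k(\BDiff(M_g)^\partial,\BDiff(M_{g-1})^\partial;\Z)=0$ for $3k<2g-2$.
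\item[(b)] $H_k(\BDiff(M_g)^\partial,\BDiff(M_{g-1})^\partial;\Z[\tfrac12])=0$ for $k<g$.
\item[(c)] If $g\equiv 0,2,3,4,5$ or $7 \pmod{12}$ and $k=\lceil\frac13(2g-2)\rceil$, then
$$H_k(\BDiff(W_{g,1})^\partial,\BDiff(W_{g-1,1})^\partial;\Z)\neq0.$$
\end{enumerate}
\end{theorem}

Thus $s_g$ is an isomorphism on $H_k(-;\Z)$ for $k\leq\frac13(2g-4)$, and on $H_k(-;\Z[\frac12])$ for $k\leq g-1$. Part (a) contains the conjecture of \cite{Pe13}. For $g\equiv4,7\pmod{12}$ the non-zero groups in (c) lie on the line $3k=2g-2$. So the slope and the constant in (a) are both optimal, for every $n\geq 4$.

\subsection{Ideas behind the proof}
As in \cite{Pe13}, the diffeomorphism group of $W_{g,1}$ acts on a \emph{Wall pairing} $\W_g$ made from $\pi_n$ and $\pi_{n+1}$. The group $G_g=\Aut(\W_g)$ is an extension of $\GL_g(\Z)$ by a finite $2$-group. The proof has two halves.

The first half shows that stability in ranges of slope at most $1$ passes from the groups $G_g$ to the moduli spaces. The complex of embedded handles used in \cite{GRW,Pe13} is only known to be about $g/2$-connected. We fix the homotopy classes of the handles in advance. The resulting space is $(m-2)$-acyclic when there are $m$ handles (Section \ref{sec: handles}). Theorem \ref{thm: tame} turns this into a bound on cells, in the sense of Galatius, Kupers and Randal-Williams \cite{GKRW}. That theorem is a chain-level relative of results on polynomial coefficient systems in \cite{MPP,KMP}. It needs the connectivity of a poset of splittings (Section \ref{sec: blocks}). The analogous result for $\GL_g$ is due to Charney \cite{Ch}, and our null-homotopy is borrowed from Looijenga and van der Kallen \cite{LK}.

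The second half concerns $G_g$ (Section \ref{sec: ss}). Away from $2$ we quote the known range for $\GL_g(\Z)$ \cite{KMP,BMS}. At $2$ we use the stability Hopf algebra of Randal-Williams \cite{RW}. Wang \cite{Wang} used it to show that slope $\frac23$ is optimal for $\GL_g(\F_2)$ and $\GL_g(\Z)$, and the classes in (c) come from her periodic families. The new difficulty is that $H_1(G_2,G_1)$ can contain a class that $\GL_2(\Z)$ does not account for. Its powers could force slope $\frac12$. We control it by evaluating the Hopf algebra on explicit cycles indexed by rooted forests.

\subsection{Remaining questions}
We do not treat $n=2,3$, where the disjunction theorem used in Section \ref{sec: handles} does not apply. We do not claim that (b) is optimal. For the residues of $g$ not listed in (c), we do not determine the first non-zero relative group.

\section{Basic Definitions}

Throughout, $n\geq4$. Tensor products and colimits of chain complexes are derived, and $[1]$ denotes suspension. A complex is \emph{$c$-connective} if its homology vanishes in degrees below $c$.

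\subsection{The Moduli Spaces}
Put
$$R=\{*\}\sqcup\coprod_{g\geq1}\BDiff(W_{g,1})^\partial .$$
Model its components by submanifolds of $[0,1]^{2n+1}\times\mathbb{R}^\infty$ that agree with $[0,1]^{2n+1}\times\{0\}$ near the boundary, and let $*$ be the cube itself. Little cubes then make $R$ an $E_{2n+1}$-algebra, whose product is boundary connected sum. Let $\sigma\in R$ be a point in the component $g=1$.

Fix $M$ and a disk in $\partial M$. Let $\cN=\coprod_N\BDiff(N)^\partial$, where $N$ runs over all compact $3$-connected manifolds with boundary $\partial M$, up to diffeomorphism relative to the boundary. The disk orients each $N$. Boundary connected sum at the disk makes $\cN$ a right $R$-module, and $\sigma$ acts by the stabilization map.

\subsection{Embedded Handles}\label{sub: handles}
We use the handles of \cite{GRW,Pe13}. Let $H$ be obtained from $W_{1,1}$ by attaching $[0,1]\times D^{2n}$ along $\{1\}\times D^{2n}$. Its \emph{core} is the union of the spheres $S^n\vee S^{n+1}$, the disk $\{0\}\times D^{2n}$, and an arc joining them. The manifold $H$ can be shrunk by an isotopy into any neighborhood of its core.

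Choose $m$ disjoint collar charts $[0,1)\times D^{2n}\to N$ based in the fixed disk. A \emph{handle of type $i$} is an embedding $H\to N$ that agrees with the $i$th chart near $\{0\}\times D^{2n}$ and meets $\partial N$ nowhere else. For $I\subset\{1,\dots,m\}$, consider the map $\cN\to\cN$ that attaches a copy of $W_{1,1}$ at each chart $i\in I$. The complement of disjoint handles in $N$ is again $3$-connected. So, by isotopy extension, the homotopy fibre of this map over $N$ is equivalent to the space of tuples of handles, one of each type $i\in I$, with disjoint cores.

\section{The Algebraic Invariants}

\subsection{Intersection Products and Vector Bundles}
Let $N$ be a compact, oriented, $3$-connected $(2n+1)$-manifold. We recall the invariants of Wall \cite{Wall}; the formulas are collected in \cite[Section 3.1]{Pe16}. Every class in $\pi_n(N)$ or $\pi_{n+1}(N)$ is represented by an embedding, unique up to regular homotopy. Normal bundles and intersections define maps
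$$\alpha_n:\pi_n(N)\to\pi_{n-1}(SO_{n+1}),\qquad \alpha_{n+1}:\pi_{n+1}(N)\to\pi_n(SO_n),$$
$$\lambda:\pi_n(N)\times\pi_{n+1}(N)\to\Z,\qquad q:\pi_{n+1}(N)\times\pi_{n+1}(N)\to\pi_{n+1}(S^n)=\F_2 .$$
Let $\rho:\pi_n(N)\to\pi_{n+1}(N)$ be composition with the Hopf map. Let $\partial:\pi_{n+1}(S^n)\to\pi_n(SO_n)$ be the boundary map of $SO_{n+1}\to S^n$. The maps $\alpha_n$ and $\rho$ are additive, $\lambda$ is bilinear, $q$ is symmetric bilinear, and
\begin{equation}\label{eq: wall}
2\rho=0,\qquad q(\rho x,y)=\lambda(x,y)\bmod2,\qquad \alpha_{n+1}(y+y')=\alpha_{n+1}(y)+\alpha_{n+1}(y')+\partial q(y,y').
\end{equation}
Moreover, $\alpha_n(x)=0$ implies $\alpha_{n+1}(\rho x)=0$, and $q(y,y)$ is a function of $\alpha_{n+1}(y)$ that does not depend on $N$.

Let $\Lambda$ be the image of $\partial$, a group of order $1$ or $2$. Both cases will be treated. Every element of $\Lambda$ is a value of $\alpha_{n+1}$ on $W_{1,1}$, where $q$ is alternating. Hence $q(y,y)=0$ whenever $\alpha_{n+1}(y)\in\Lambda$.

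\subsection{Wall Pairings}
The following notion is wider than the one with the same name in \cite{Pe13}. It is a simplified version of the Wall forms of \cite{Pe16}.

\begin{defn}
A \emph{Wall pairing} $\V=(X,Y,\lambda,\rho,q,\alpha)$ consists of finitely generated abelian groups $X$ and $Y$, a bilinear map $\lambda:X\times Y\to\Z$, a homomorphism $\rho:X\to Y$, an alternating bilinear map $q:Y\times Y\to\F_2$, and a function $\alpha:Y\to\Lambda$. We require (\ref{eq: wall}), with $\alpha$ in place of $\alpha_{n+1}$, and $\alpha\rho=0$.
\end{defn}

A manifold $N$ as above has a Wall pairing $\V(N)$, with $X=\ker\alpha_n$ and $Y=\alpha_{n+1}^{-1}(\Lambda)$. Put $\W_g=\V(W_{g,1})$. Here $X$ has a basis $x_1,\dots,x_g$, we have $Y=\bigoplus\Z y_i\oplus\bigoplus\F_2\,\rho x_i$, and
$$\lambda(x_i,y_j)=\delta_{ij},\qquad q(y_i,y_j)=0,\qquad\alpha(y_i)=0 .$$
Since $N\vee W_{g,1}\to N\times W_{g,1}$ is $(n+3)$-connected, $\V(N\natural W_{g,1})$ is the orthogonal sum $\V(N)\oplus\W_g$.

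An automorphism of $\W_g$ that fixes $X$ has the form $y_i\mapsto y_i+\sum_j s_{ij}\rho x_j$. Therefore
\begin{equation}\label{eq: G}
G_g:=\Aut(\W_g)=\{\text{symmetric } (s_{ij})\text{ over }\F_2\text{ with }\partial s_{ii}=0\}\rtimes\GL_g(\Z).
\end{equation}

A \emph{block of rank $r$} in $\V$ is a sub-pairing isomorphic to $\W_r$. The \emph{genus} $g(\V)$ is the largest rank of a block in $\V$.

\begin{lemma}\label{lem: blocks}
\begin{enumerate}
\item[(i)] If the $r\times r$ matrix $(\lambda(x_i,y_j))$ is invertible over $\Z$, then the elements $x_i,y_i,\rho x_i$ span a block of rank $r$.
\item[(ii)] If $B$ is a block of rank $r$, then $\V=B\oplus B^\perp$ and $g(\V)=r+g(B^\perp)$.
\item[(iii)] If $B$ is a block of rank $r$, then $\V\cong\W_g$ if and only if $B^\perp\cong\W_{g-r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Change basis so that the matrix is the identity. Add $\sum_{i<j}q(y_i,y_j)\rho x_i$ to $y_j$, which makes $q$ vanish on the $y_j$. Then add $\rho x_j$ to $y_j$ if $\alpha(y_j)\neq0$. The $\rho x_i$ are independent because $q(\rho x_i,y_j)=\delta_{ij}$.

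(ii) In terms of a standard basis of $B$, the projection to $B^\perp$ is
\begin{equation}\label{eq: proj}
x\mapsto x-\sum_i\lambda(x,y_i)x_i,\qquad y\mapsto y-\sum_i\lambda(x_i,y)y_i+\sum_iq(y,y_i)\rho x_i .
\end{equation}
By (i) and the Smith normal form, $g(\V)$ is the minimum over primes $p$ of the rank of $\lambda$ modulo $p$. This gives the formula for the genus.

(iii) Suppose $\V\cong\W_g$. By (ii), $B^\perp$ contains a block of rank $g-r$. Comparing ranks and orders of torsion subgroups shows that its complement in $B^\perp$ is zero. The converse is clear.
\end{proof}

\section{High Connectivity of the Space of Handles}\label{sec: handles}

We use the following case of the disjunction theorem of Wells \cite{We} and Hatcher--Quinn \cite{HQ}. Let $Z$ be a compact $(2n+1)$-manifold, $n\geq4$. Let $P$ be a closed submanifold of its interior and $Q$ a compact neat submanifold, both of dimension $n+1$. Assume that $Z$, $P$ and $Q$ are $2$-connected. A transverse intersection $P\cap Q$ then has a framed bordism class in $\pi_1^s=\F_2$, and if this class is zero, $P$ can be isotoped off $Q$. For two spheres in $N$ the class is Wall's $q$.

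\begin{proposition}\label{prop: disjoin}
Let $(x,y)$ be the standard basis of a block $B\subset\V(N)$ of rank one. Let $\phi_1,\dots,\phi_l$ be handles, none of type $i$, whose spheres are in general position and represent elements of $B^\perp$. Then there is a handle of type $i$ whose spheres represent $x$ and $y$, and whose core misses the cores of all the $\phi_j$.
\end{proposition}

\begin{proof}
Let $Q_j$ be the $(n+1)$-sphere of $\phi_j$, and let $P$ be an embedded sphere representing $y$. Suppose that $P$ misses $Q_1,\dots,Q_{j-1}$. Let $Z$ be the complement of a thin open regular neighborhood of these spheres. They have codimension $n\geq 4$, so $Z$ is $2$-connected. The manifold $Q_j\cap Z$ is the complement in $Q_j$ of a neighborhood of finitely many circles, so it is $2$-connected too. The class of $P\cap Q_j$ is $q(y,[Q_j])=0$. Hence $P$ can be moved off $Q_j$ inside $Z$. By induction, $P$ misses every $Q_j$.

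Next use the Whitney trick to move $P$ off the $n$-spheres of the $\phi_j$. Represent $x$ by an embedded sphere $P'$ in general position. Use the Whitney trick again to move $P'$ off the $Q_j$ and to make it meet $P$ transversely in one point. In each move the Whitney disk can be chosen to miss all the other spheres, so no new intersections appear. A small isotopy moves $P\cup P'$ off the arcs of the cores.

The spheres $P$ and $P'$ have trivial normal bundles, so their union has a neighborhood diffeomorphic to $W_{1,1}$. Join it to the $i$th chart along a generic arc.
\end{proof}

Fix a block of rank $m$ in $\V(N)$ with standard basis $x_i,y_i$. For $I\subset\{1,\dots,m\}$, let $E_I$ be the space of tuples $(\phi_i)_{i\in I}$ with disjoint cores, where $\phi_i$ is a handle of type $i$ representing $(x_i,y_i)$. Forgetting handles makes $K_p=\coprod_{|I|=p+1}E_I$ a semi-simplicial space.

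\begin{theorem}\label{thm: cube}
$\widetilde H_k(|K_\bullet|;\Z)=0$ for $k\leq m-2$. Equivalently, the total cofibre of the cube $I\mapsto C_*(E_I)$ is $m$-connective.
\end{theorem}

\begin{proof}
We compare with a discrete complex, following \cite{GRW}. Choose countable dense subsets $Z_i\subset E_{\{i\}}$ such that the spheres of all members of $\bigcup Z_i$ are in general position. This can be done one member at a time, using a countable basis of the topology.

For $u\in E_I$, define a flag complex $K(u)$ as follows. Its vertices are the members of $\bigcup_{j\notin I}Z_j$ whose cores miss those of $u$. Two vertices are adjacent if their cores are disjoint, which forces their types to differ. Disjointness is an open condition, so Proposition \ref{prop: disjoin} gives the following property for every $j\notin I$:
\begin{enumerate}
\item[($*$)] any finite set of vertices, none of type $j$, has a common neighbor of type $j$.
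\end{enumerate}

A flag complex with $l$ types and property ($*$) is $(l-2)$-connected. This is clear for $l\leq1$. In general, the link of a vertex has property ($*$) with $l-1$ types, so it is $(l-3)$-connected by induction. The complex is obtained from the full subcomplex on the first $l-1$ types by coning off such links. The inclusion of that subcomplex is therefore $(l-2)$-connected, and by ($*$) it is trivial on homotopy groups. We conclude that $K(u)$ is $(m-|I|-2)$-connected.

Give each $Z_j$ the discrete topology. For disjoint $I$ and $J$, let $D_{I,J}\subset E_I\times\prod_{j\in J}Z_j$ be the open subspace on which all cores are disjoint. Put $\widehat K_p=\coprod_{|I|+|J|=p+1}D_{I,J}$, with the handles ordered by type. The inclusion of the terms with $J=\emptyset$ and the maps $D_{I,J}\to E_{I\cup J}$ make $K_\bullet$ a retract of $\widehat K_\bullet$.

Filter the augmented chain complex of $\widehat K_\bullet$ by $|I|$. The summand of the associated graded that belongs to $I$ is the mapping cone of $|D_{I,\bullet}|\to E_I$, shifted up by $|I|-1$. The fibres of this map are the complexes $K(u)$. By \cite[Corollary 2.9]{GRW}, if an open sub-semi-simplicial space of the product of a semi-simplicial set with a Hausdorff space has $c$-connected fibres over that space, then its projection is $(c+1)$-connected. So the mapping cone is $(m-|I|)$-connective. Hence the augmented chain complex is $(m-1)$-connective.
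\end{proof}

\begin{corollary}[Transitivity and cancellation]\label{cor: cancel}
Suppose that $N\natural W_{j,1}\cong W_{g+j,1}$ relative to the boundary. Then $\V(N)\cong\W_g$, and every isomorphism $\W_g\to\V(N)$ is induced by a diffeomorphism $W_{g,1}\to N$ relative to the boundary.
\end{corollary}

\begin{proof}
The first claim is Lemma \ref{lem: blocks}(iii). Proposition \ref{prop: disjoin} realizes the given isomorphism by $g$ disjoint handles. Their complement is contractible with boundary $S^{2n}$. It is thus a disk whose boundary is parametrized by some $f\in\operatorname{Diff}^+(S^{2n})$, and we must show that $f$ is isotopic to the identity.

The hypothesis gives a diffeomorphism $\tilde f$ of $W=W_{g+j,1}$ that restricts to $f^{\pm1}$ on the boundary. Now $W$ lies in the boundaries of both $V=\natural^{g+j}(S^n\times D^{n+2})$ and $V'=\natural^{g+j}(D^{n+1}\times S^{n+1})$. The maps $H_n(W)\to H_n(V)$ and $H_{n+1}(W)\to H_{n+1}(V')$ are isomorphisms. So the manifold obtained by gluing $V$ to $V'$ along $\tilde f$ is contractible. Its boundary is the homotopy sphere defined by $f^{\pm1}$, which is therefore standard. By Cerf's theorem \cite{Ce}, $f$ is isotopic to the identity.
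\end{proof}

\section{High Connectivity of the Poset of Blocks}\label{sec: blocks}

Let $\cB_m(\V)$ be the poset of non-zero blocks of rank at most $m$ in $\V$. Put $J_m(\V)=\widetilde C_*(\cB_m(\V))[1]$, so that $J_0(\V)=\Z$.

\begin{theorem}\label{thm: poset}
If $0\leq m\leq g(\V)$, then $J_m(\V)$ is $m$-connective.
\end{theorem}

\begin{proof}
We use induction on $m$, for all $\V$ at once. Let $m\geq1$ and choose a block $B_1$ of rank one, with basis $(x,y)$. Let $\V_x$ be the sub-pairing with groups $X$ and $\ker\lambda(x,-)$. Consider the inclusion
$$\iota:\cB_{m-1}(\V_x)\longrightarrow\cB_m(\V).$$
If $B$ lies in the source, then $B+B_1$ is a block by Lemma \ref{lem: blocks}(i), since the matrix of $\lambda$ on it is block triangular. The inequalities $B\leq B+B_1\geq B_1$ show that $\iota$ is null-homotopic. It is therefore enough to show that the mapping cone of $\iota$ is $(m-1)$-connective.

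The cone is the homotopy colimit over $B\in\cB_m(\V)$ of $\widetilde C_*(\iota^{-1}(\cB_m(\V)_{\leq B}))[1]$. Filter this functor by the rank $r$ of $B$. The poset of blocks above $B$ is $\cB_{m-r}(B^\perp)$, so the associated graded is the sum of the complexes
$$J_{m-1}(B\cap\V_x)\otimes J_{m-r}(B^\perp).$$
The second factor is $(m-r)$-connective, by induction and Lemma \ref{lem: blocks}(ii).

We claim that the first factor is $(r-1)$-connective. If $B\not\subset\V_x$, then $B\cap\V_x$ has genus $r-1$, because the projection of $x$ to $B$ is a non-zero multiple of a basis vector. The factor is then $J_{r-1}(B\cap\V_x)$, and induction applies. If $B\subset\V_x$ and $r<m$, then the poset has a largest element and the factor is acyclic. If $B\subset\V_x$ and $r=m$, then induction applies again.
\end{proof}

\section{Resolutions of Moduli Spaces}

\subsection{Tame Modules}
Let $\mathsf Q$ be the symmetric monoidal groupoid of Wall pairings. We work in the $\infty$-category of functors from $\mathsf Q$ to chain complexes, with the Day convolution product
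$$(F\otimes F')(\V)=\bigoplus_{\V=A\oplus B}F(A)\otimes F'(B).$$
Its unit $\one$ is $\Z$ on the zero pairing and $0$ elsewhere.

Taking Wall pairings gives a map of $E_2$-algebras $R\to\mathsf Q$ and a compatible map of modules $\cN\to\mathsf Q$. Chains on the homotopy fibres of these maps form an augmented $E_2$-algebra $\uR$ and a right $\uR$-module $\uN$. Let $U$ be the constant functor $\Z$. Let $\uG$ be the commutative algebra that is $\Z$ on pairings isomorphic to some $\W_g$, and $0$ elsewhere. There is a map of algebras $\uR\to\uG$. It is an isomorphism on $H_0$, by Corollary \ref{cor: cancel}.

For a right $\uR$-module $F$, put $TF=F\otimes_{\uR}\one$. Put $\Br\uR=\one\otimes_{\uR}\one$ and $\Br\uG=\one\otimes_{\uG}\one$. The non-degenerate simplices of the bar constructions over $\uG$ correspond to flags of blocks. Thus
\begin{equation}\label{eq: bar}
(U\otimes_{\uG}\one)(\V)\simeq J_{g(\V)}(\V),\qquad \Br\uG(\W_r)\simeq J_{r-1}(\W_r)[1]\quad(r\geq1).
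\end{equation}
By Theorem \ref{thm: poset}, these complexes are $g(\V)$-connective and $r$-connective respectively.

As $\uR$ is an $E_2$-algebra, its product $\uR\otimes\uR\to\uR$ is a map of algebras. Restricting along it gives a module $F$ two commuting actions, each equivalent to the original one. Geometrically, these are boundary connected sums at two disjoint disks. If $TF$ is formed with the first action, it is a module through the second, and $TTF=F\otimes_{\uR\otimes\uR}\one$. The maps $\uR\to\uR\otimes\uR\to\uR$ show that
\begin{equation}\label{eq: retract}
TF\text{ is a retract of }TTF.
\end{equation}

For $B\cong\W_r$, put $(S^BF)(\V)=F(\V\oplus B)$. This is a module through the second action, and the first action gives a map of modules $F\otimes_\Z\uR(B)\to S^BF$. Write $S=S^{\W_1}$, and let $\Delta F$ be the cofibre of $\sigma:F\to SF$.

\begin{defn}
A module $F$ is \emph{tame} if $\Delta^mF$ takes $m$-connective values for every $m\geq0$.
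\end{defn}

Tame modules are closed under extensions, summands and suspension. If $F$ is tame, then so is $(\Delta F)[-1]$, and hence so is $SF$. The map $F\to S^BF$ given by $\sigma^r$ is the composite $F\to SF\to\dots\to S^rF$. It follows that
\begin{equation}\label{eq: shift}
\text{if $F$ is tame, so are $S^BF$ and $(S^BF/F)[-1]$.}
\end{equation}

\begin{lemma}\label{lem: tame}
The modules $\uN$ and $\uR$, and the fibre of $\uR\to\uG$, are tame.
\end{lemma}

\begin{proof}
The complex $\Delta^m\uN(\V)$ is the total cofibre of the cube whose vertex at $I\subset\{1,\dots,m\}$ is $\uN(\V\oplus\bigoplus_{i\notin I}\W_1)$. This cube comes from a cube of spaces. A point of its last vertex is a manifold $N$ with an isomorphism $\V(N)\cong\V\oplus\W_m$. By Section \ref{sub: handles}, the homotopy fibres over this point form the cube $I\mapsto E_I$. Theorem \ref{thm: cube} shows that $\uN$ is tame.

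Now take $M=D^{2n+1}$. By Corollary \ref{cor: cancel}, the components $\coprod_{g\geq0}\BDiff(W_{g,1})^\partial$ give a summand $\uR'$ of the module $\uN$. The fibre $F$ of $\uR\to\uR'$ is $0$-connective and supported on the zero pairing. So $\Delta F=F[1]$, and $F$ is tame. Hence $\uR$ is tame.

Finally, the fibre of $\uR\to\uG$ is $0$-connective, and $\Delta\uG=0$ by Lemma \ref{lem: blocks}(iii). So this fibre is tame as well.
\end{proof}

\subsection{Cells of Tame Modules}

\begin{theorem}\label{thm: tame}
If $F$ is tame, then $TF(\V)$ is $g(\V)$-connective for every $\V$.
\end{theorem}

\begin{proof}
\emph{Step 1: a comparison map.}
Write $\odot$ for the objectwise tensor product of functors, and put $J=U\otimes_{\uG}\one$. We define a map
$$\Psi_F:TF\longrightarrow F\odot J$$
on bar constructions. In simplicial degree $p$ and at $\V$, both sides are sums over the decompositions $\V=A\oplus B_1\oplus\dots\oplus B_p$ in which the $B_i$ are blocks. On each summand, $\Psi_F$ is the first action
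$$F(A)\otimes\uR(B_1)\otimes\dots\otimes\uR(B_p)\longrightarrow F(\V).$$
This is a simplicial map, and it is a map of modules for the second action. The required coherence comes from writing $F=F\odot U$ and $\uR=\uR\odot\uG$. Indeed $\odot$ is restriction along the diagonal of $\mathsf Q$, and so is lax symmetric monoidal for Day convolution.

Filter both sides by the rank $r$ of $B=B_1\oplus\dots\oplus B_p$. The zeroth face map does not increase $r$, and the other faces preserve it or are zero. The second action preserves $r$. Now apply $T$ for the second action and evaluate at $\V$. On the $r$th graded piece, $T\Psi_F$ is the sum, over the blocks $B\subset\V$ of rank $r$, of the composites
\begin{equation}\label{eq: piece}
\begin{aligned}
TF(B^\perp)\otimes\Br\uR(B)&\xrightarrow{\,1\otimes c_B\,}TF(B^\perp)\otimes\uR(B)\otimes\Br\uG(B)\\
&\xrightarrow{\ \ \ \ \ \ \ }T(S^BF)(B^\perp)\otimes\Br\uG(B).
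\end{aligned}
\end{equation}
The map $c_B:\Br\uR(B)\to\uR(B)\otimes\Br\uG(B)$ multiplies the factors $\uR(B_i)$ together and records the decomposition of $B$. The second map is induced by the first action. For $r=0$ the composite is the identity.

\emph{Step 2: the induction.}
We prove the following two statements by induction on $g$.
\begin{enumerate}
\item[(A$_g$)] $TF(\V)$ is $g$-connective whenever $F$ is tame and $g(\V)=g$.
\item[(B$_g$)] The cofibre of $c_B$ is $(g+1)$-connective for $B\cong\W_g$.
\end{enumerate}
By (\ref{eq: bar}), statement (B$_g$) implies that $\Br\uR(\W_g)$ is $g$-connective. For $g=0$ we have $TF(\V)=F(\V)$ and $c_B$ is the identity, so both statements hold. Let $g\geq1$ and assume both for smaller values.

Let $F$ be tame, let $g(\V)=g$, and let $1\leq r\leq g$. Then $B^\perp$ has genus $g-r$. By (A$_{g-r}$) and (\ref{eq: shift}), the map $TF(B^\perp)\to T(S^BF)(B^\perp)$ is a map of $(g-r)$-connective complexes that is surjective on $H_{g-r}$. So the second map in (\ref{eq: piece}) is a map of $g$-connective complexes that is surjective on $H_g$. Its cofibre is thus $(g+1)$-connective. If (B$_r$) holds, the cofibre of the first map is $(g+1)$-connective too. In summary:
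\begin{equation}\label{eq: step}
\text{if (B$_r$) holds, the cofibre of (\ref{eq: piece}) is $(g+1)$-connective.}
\end{equation}

To prove (B$_g$), take $F=\uR$, which is tame, and $\V=\W_g$. For $l\geq1$ the poset of blocks of $\W_l$ has a largest element, so $J(\W_l)\simeq0$. Hence $\Psi_{\uR}$ is the identity of $\one$, and the cofibre of $T\Psi_{\uR}$ is zero. By (\ref{eq: step}), the graded pieces of this cofibre with $r<g$ are $(g+1)$-connective. So the remaining piece is $(g+2)$-connective. That piece has $B=\V$ and $B^\perp=0$, and it is the cofibre of $c_B$. This proves (B$_g$).

To prove (A$_g$), let $F$ be any tame module. Now (\ref{eq: step}) applies for all $r$, so the cofibre of
$$T\Psi_F:TTF(\V)\longrightarrow T(F\odot J)(\V)$$
is $(g+1)$-connective. Filter the target by the rank of the bar factors. The graded pieces are sums of complexes $F(B^\perp)\otimes J(B^\perp)\otimes\Br\uR(B)$. These are $g$-connective by (\ref{eq: bar}) and (B$_r$). Hence $TTF(\V)$ is $g$-connective, and by (\ref{eq: retract}) so is $TF(\V)$.
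\end{proof}

Take colimits over the pairings of each genus. This turns $\uR$, $\uN$ and $\uG$ into graded chain complexes
$$\mathbf R=C_*(R),\qquad\mathbf N=C_*(\cN),\qquad\mathbf G=C_*\Big(\coprod_g BG_g\Big).$$
For a graded right $\mathbf R$-module $\mathbf Y$, let $(\mathbf Y/\sigma)(g)$ be the cofibre of $\sigma:\mathbf Y(g-1)\to\mathbf Y(g)$.

\begin{corollary}\label{cor: compare}
The complex $(\mathbf N/\sigma)(g)$ has a finite filtration with quotients $C_j\otimes(\mathbf R/\sigma)(g-j)$ for $0\leq j\leq g$, where $C_j$ is $j$-connective. The cofibre of $(\mathbf R/\sigma)(g)\to(\mathbf G/\sigma)(g)$ has a finite filtration with quotients $C'_j\otimes(\mathbf R/\sigma)(g-j)$ for $1\leq j\leq g$, where $C'_j$ is $(j+1)$-connective.
\end{corollary}

\begin{proof}
Write $\mathbf Y/\sigma=\mathbf Y\otimes_{\mathbf R}(\mathbf R/\sigma)$ and filter the left module $\mathbf R/\sigma$ by genus. Since $\mathbf R(0)=\Z$, the quotients are $(\mathbf Y\otimes_{\mathbf R}\Z)(j)\otimes(\mathbf R/\sigma)(g-j)$. Apply this to $\mathbf Y=\mathbf N$ and to the cofibre of $\mathbf R\to\mathbf G$, and use Lemma \ref{lem: tame} and Theorem \ref{thm: tame}.
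\end{proof}

\section{The Spectral Sequence and Homological Stability}\label{sec: ss}

It remains to study the groups $G_g$. The main work is at the prime $2$.

\begin{theorem}\label{thm: G}
$H_k(G_g,G_{g-1};\F_2)=0$ for $3k<2g-2$. This group is non-zero for the pairs $(g,k)$ in Theorem \ref{thm: main}(c).
\end{theorem}

Until Section \ref{sub: end}, all coefficients are in $\F=\F_2$.

\subsection{The Hopf Algebra}
We use the Hopf algebra of \cite[Section 8]{RW}. Let $\cA^{g,e}$ be the $e$th cohomology group of the genus $g$ part of $\Br\mathbf G=\F\otimes_{\mathbf G}\F$. It is finite dimensional, and by (\ref{eq: bar}) it vanishes for $e<g$. Since $\mathbf G$ is an $E_\infty$-algebra, $\cA$ is a connected cocommutative Hopf algebra. Its product is dual to deconcatenation of bar words.

Let $a$ generate $\cA^{1,1}=\F$. Let $A(0)$ be the $\cA$-module with basis $1$ and $a\cdot 1$. It is the cohomology of $\F\otimes_{\mathbf G}\mathbf G/\sigma$. The module $\mathbf G/\sigma$ is the cobar construction of this $\Br\mathbf G$-comodule, so there is a spectral sequence
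\begin{equation}\label{eq: ss}
E_2^{s,g,e}=\Ext^s_\cA(A(0),\F)^{g,e}\ \Longrightarrow\ H_{e-s}(G_g,G_{g-1}).
\end{equation}
It has finitely many columns in each genus, and $d_l$ changes $(s,g,e)$ by $(l,0,l-1)$.

We call $t=3e-2g$ the \emph{degree}. On the diagonal $e=g$ we have $t=g$, and all other elements of $\cA$ have degree at least $4$. A class in $\Ext^{s,t}$ contributes to $H_k$ with
\begin{equation}\label{eq: deg}
2g-3k=3s-t.
\end{equation}

The ordered decompositions of $\W_2$ into two blocks of rank one form the set $G_2/(G_1\times G_1)$. So $\cA^{2,2}$ is the group of homomorphisms $\chi:G_2\to\F$ that vanish on $G_1\times G_1$. Such a $\chi$ takes the value $\chi(\gamma)$ on the difference of a decomposition and its image under $\gamma$. One element of $\cA^{2,2}$ is the sign character
$$b:G_2\to\GL_2(\F_2)\to\F .$$
The only other non-zero homomorphisms $\GL_2(\Z)\to\F$ are $\det$ and $b+\det$, and these do not vanish on diagonal matrices. By (\ref{eq: G}) there are two cases.
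\begin{itemize}
\item If $\Lambda=0$, the symmetric matrices are generated by conjugates of elements of $G_1\times G_1$. So $b$ spans $\cA^{2,2}$.
\item If $\Lambda\neq0$, then $G_2=\GL_2(\Z)\times\Z/2$. So $\cA^{2,2}$ has the basis $b,w_2$, where $w_2$ is the projection to $\Z/2$.
\end{itemize}

The homomorphisms $\GL_g(\Z)\to G_g\to\GL_g(\Z)$ make the corresponding Hopf algebra $\cA_\Z$ of the groups $\GL_g(\Z)$ a retract of $\cA$. The retraction kills $w_2$. The classes $a$ and $b$ are pulled back from the groups $\GL_g(\F_2)$.

Let $A(1)$ be the subalgebra of the Steenrod algebra generated by $Sq^1$ and $Sq^2$. Wang \cite[Section 1.1]{Wang} shows that the stability Hopf algebra of the groups $\GL_g(\F_2)$, which is the dual of the diagonal part, maps onto the dual of $A(1)$. Dualizing gives maps of Hopf algebras
\begin{equation}\label{eq: A1}
A(1)\longrightarrow\cA_\Z\longrightarrow\cA,\qquad Sq^1\mapsto a,\quad Sq^2\mapsto b .
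\end{equation}
Thus $a^2=0$, $b^2=aba$, and $b$ has coproduct $b\otimes1+a\otimes a+1\otimes b$.

\subsection{Cycles From Forests}
When $\Lambda\neq0$, put
$$w_3=[a,w_2],\qquad w_5=[b,w_3].$$

\begin{proposition}\label{prop: forests}
The composite (\ref{eq: A1}) is injective. If $\Lambda\neq0$, then $w_2$ is primitive, $w_2^2\neq0$, $w_3^2\neq0$, and $w_5$ does not lie in the span of $[w_2,w_3]$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a rooted forest with $g$ vertices, in which some roots may be colored red or blue. Define a Wall pairing with $X=\bigoplus\Z x_i$ and $Y=\bigoplus\Z y_i\oplus\bigoplus\F_2\,\rho x_i$, indexed by the vertices, as follows:
\begin{itemize}
\item $\lambda_{ij}=\lambda(x_i,y_j)$ is $1$ if $j=i$ or $j$ is a child of $i$, and $0$ otherwise;
\item $q_{ij}=q(y_i,y_j)$ is $1$ if one of $i,j$ is red and the other is blue, and $0$ otherwise;
\item $\alpha(y_i)=0$.
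\end{itemize}
By Lemma \ref{lem: blocks}(i), every set $S$ of vertices spans a block $B_S$, and the whole pairing is isomorphic to $\W_g$. An ordering of the vertices gives a full flag of such blocks, and so a decomposition into blocks of rank one. The sum of these decompositions over all orderings is a $g$-cycle in $\Br\uG(\W_g)$, since its faces cancel in pairs. Write $f(\Phi)$ for the value of $f\in\cA^{g,g}$ on this cycle.

We claim that for diagonal classes $f$ and $f'$,
\begin{equation}\label{eq: product}
(ff')(\Phi)=\sum_Sf(\Phi|S)\,f'(\Phi/S),
\end{equation}
where $|S|$ is the degree of $f$. Here $\Phi|S$ is the induced forest on $S$, and $\Phi/S$ is obtained by \emph{contracting} the vertices of $S$ one at a time. To contract $i$, delete it and attach its children to its parent. If $i$ is a root, its children instead become roots and inherit its color, if it has one.

To prove the claim, we need only check that the projections of the other generators to $B_{\{i\}}^\perp$ are described by $\Phi/\{i\}$. By (\ref{eq: proj}), they satisfy
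$$\lambda'_{jl}=\lambda_{jl}-\lambda_{ji}\lambda_{il},\qquad q'_{jl}=q_{jl}+\lambda_{ij}q_{il}+q_{ij}\lambda_{il},\qquad\alpha(y'_j)=\partial(\lambda_{ij}q_{ij}).$$
The last expression is zero, because a child is never colored. The first two give the contraction rule, up to signs. The signs can be removed by negating some pairs $(x_j,y_j)$, which does not change the blocks.

We have $a(\Phi)=1$ on one vertex. On two vertices, the two decompositions differ in $\GL_2(\F_2)$ by an element of order $3$ if there is an edge, and of order $2$ if there is none. So
$$b(\Phi)=1\iff\Phi\text{ has no edge.}$$
On the chain with three vertices, (\ref{eq: product}) gives $ba=1$ and $ab=0$. Hence $[a,b]\neq0$. The primitives of $A(1)$ are spanned by $Sq^1$ and $[Sq^1,Sq^2]$, so (\ref{eq: A1}) is injective.

Now suppose $\Lambda\neq0$. In rank two there are exactly two complements to $\rho X$ in $Y$ on which $\alpha$ vanishes, and $w_2$ is the action of $G_2$ on them. Each decomposition determines one of them. For the two decompositions of a forest on $\{1,2\}$, these complements contain $y_1$ and $y_2$ respectively, and they agree exactly when $q_{12}=0$. So
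$$w_2(\Phi)=1\iff\Phi\text{ is a red root and a blue root.}$$
The square of the generator dual to $a$ is the cycle of two uncolored roots. As $w_2$ vanishes on it, $w_2$ is primitive.

On three vertices, $w_2a$ counts the red--blue pairs in $\Phi$, and $aw_2$ counts those in the three contractions of $\Phi$. Their sum counts the pairs created by a contraction. So
$$w_3(\Phi)=1\iff\Phi\text{ is a red root, a blue root, and a child of one of them.}$$

Let $\Phi_6$ have a red root $1$, a blue root $2$, and the edges
$$1\to3,\qquad1\to4,\qquad4\to5,\qquad2\to6 .$$
Let $\Phi_5=\Phi_6|\{1,\dots,5\}$ and $\Phi_4=\Phi_6|\{1,2,3,6\}$. We evaluate using (\ref{eq: product}).
\begin{itemize}
\item In $w_2^2(\Phi_4)$ only $S=\{1,2\}$ contributes, and the value is $1$.
\item In $w_3^2(\Phi_6)$ the first factor is non-zero for $S=\{1,2,3\},\{1,2,4\},\{1,2,6\}$. The second factor is then $1,0,0$. The value is $1$.
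\item In $(w_3b)(\Phi_5)$ the first factor is non-zero for $S=\{1,2,3\},\{1,2,4\}$. The second factor is then $0,1$.
\item In $(bw_3)(\Phi_5)$ the second factor is non-zero for $S=\{4,5\},\{3,5\},\{3,4\},\{1,3\}$. The first factor is then $0,1,1,0$. Together with the previous line this gives $w_5(\Phi_5)=1$.
\item In $(w_2w_3)(\Phi_5)$ and $(w_3w_2)(\Phi_5)$, a non-zero first factor requires $2\in S$. Then $\Phi_5/S$ has no blue root, so both values are $0$.\qedhere
\end{itemize}
\end{proof}

\subsection{The Vanishing Line}
From now on we regard $A(1)$ as a subalgebra of $\cA$. For a graded $A(1)$-module $V$ that is bounded below, put
$$\delta(V)=\sup\{\,3s-t\ :\ \Ext^{s,t}_{A(1)}(V\otimes A(0),\F)\neq0\,\}.$$
We write $\Sigma^j V$ for $V$ with its degrees raised by $j$. It is classical that $\Ext_{A(1)}(A(0),\F)$ has a basis in the bidegrees
\begin{equation}\label{eq: chart}
(s,t)=(0,0),\ (1,2),\ (1,3),\ (2,4),\ (2,5),\ (3,7),
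\end{equation}
and their translates by non-negative multiples of $(4,12)$; see \cite{Ad}. So $\delta(\F)=2$. Filtering by degree, we get $\delta(V)\leq2-t_0$ whenever $V$ is concentrated in degrees $\geq t_0$.

\begin{lemma}\label{lem: gain}
Let $V$ be concentrated in degrees $\geq t_0$, and spanned in degree $t_0$ by an element $u$. If $bu\neq0$ or $bau\neq0$, then $\delta(V)\leq1-t_0$.
\end{lemma}

\begin{proof}
Assume $t_0=0$. Modules concentrated in positive degrees have $\delta\leq1$. So we may replace $V$ by the submodule generated by $u$, and then by any non-zero quotient of it.

If $bu\neq0$, one such quotient is the module $C$ with basis $u,bu$. The module $C\otimes A(0)$ is induced from the exterior algebra on $[a,b]$. Its $\Ext$ is polynomial on a class in bidegree $(1,3)$, so $\delta(C)=0$.

If $bu=0$, then $u$ generates a copy of $A(1)/A(1)b$, with basis $1,a,ba$. The ideal $A(1)b$ has a filtration with quotients $\Sigma^2C$, $\Sigma^3C$ and $\Sigma^6\F$. These are spanned by $\{b,b^2\}$, $\{ab,bab\}$ and $\{abab\}$. Hence $\delta(A(1)b)\leq-2$. The long exact sequence gives $\delta(A(1)/A(1)b)\leq-2+3=1$.
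\end{proof}

\begin{proposition}\label{prop: sub}
There is a Hopf subalgebra $\cH\subset\cA$, containing all elements of degree at most $2$, such that $\Ext^{s,t}_\cH(A(0),\F)=0$ for $3s-t>2$.
\end{proposition}

\begin{proof}
If $\Lambda=0$, take $\cH=A(1)$. Suppose $\Lambda\neq0$. The adjoint action of $A(1)$ preserves the primitives of $\cA$. We have $a\cdot w_2=w_3$ and $a\cdot w_3=0$. Since $aw_3a=0$, we also have $b\cdot w_3=w_5$.

Let $L$ be the smallest restricted Lie algebra of primitives that contains $w_2$ and is stable under this action. It is concentrated in degrees $\geq2$, and $L_2$ and $L_3$ are spanned by $w_2$ and $w_3$. The subalgebra it generates is its restricted enveloping algebra $u(L)$ \cite{MM}. Put $\cH=u(L)A(1)$. Then $u(L)$ is normal in $\cH$. The quotient is $A(1)$, because the retraction to $\cA_\Z$ kills $L$ and is injective on $A(1)$.

Write $V_p=\Tor_p^{u(L)}(\F,\F)$. The Cartan--Eilenberg spectral sequence
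$$\Ext^{s}_{A(1)}(V_p\otimes A(0),\F)\Longrightarrow\Ext_\cH^{s+p}(A(0),\F)$$
shows that it suffices to prove
\begin{equation}\label{eq: goal}
\delta(V_p)\leq2-3p\quad\text{for all }p.
\end{equation}
The symmetric tensors $\Gamma^p(L)\subset L^{\otimes p}$ form an $A(1)$-stable subcomplex of the bar complex of $u(L)$, and this Koszul complex computes $V_p$ \cite{Pr}.

Give $L_t$ the weight $\omega(t)$, where
$$\omega(2)=\omega(4)=0,\qquad\omega(3)=1,\qquad\omega(5)=\omega(6)=2,\qquad\omega(t)=t^2\ \text{ for }t\geq7 .$$
Then $\omega(t+t')\geq\omega(t)+\omega(t')$, with equality only for $t=t'=2$ and $t=t'=3$. Filter by weight. In the associated graded of $L$, all brackets and squares vanish except the squares of $w_2$ and $w_3$. These two are non-zero by Proposition \ref{prop: forests}. The enveloping algebra of the associated graded is therefore
$$\F[w_2]/(w_2^4)\otimes\F[w_3]/(w_3^4)\otimes(\text{an exterior algebra on generators of degree}\geq4).$$
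Its cohomology is exterior on classes in bidegrees $(p,t)=(1,2)$ and $(1,3)$, tensored with a polynomial algebra whose generators all have $3p-t\leq-1$. So $V_p$ is concentrated in degrees $\geq3p$, apart from at most one class of degree $2$ in $V_1$ and at most one class of degree $5$ in $V_2$. This proves (\ref{eq: goal}) unless one of these two classes is present.

The module $V_1$ is the quotient of $L$ by brackets and squares. Its bottom class is $u=w_2$, and $bau=w_5$. This is non-zero in $V_1$, because $w_5$ is not in the span of $[w_2,w_3]$. Lemma \ref{lem: gain} gives $\delta(V_1)\leq-1$.

Write $x\vee y=x\otimes y+y\otimes x$. If $V_2$ is non-zero in degree $5$, then it is spanned there by $u=w_2\vee w_3$, and $[w_2,w_3]=0$. We have
$$bu=(b\cdot w_2)\vee w_3+w_2\vee w_5 .$$
In degree $7$, the group $\Gamma^3(L)$ is spanned by the sum of the three arrangements of $w_2\otimes w_2\otimes w_3$. The boundary of this element is $w_2^2\vee w_3$. Since $w_5\neq0$, the cycle $bu$ has a non-zero component in $L_2\otimes L_5$, so it is not a boundary. Lemma \ref{lem: gain} gives $\delta(V_2)\leq-4$.
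\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: G}]
We use the approximation argument of Adams \cite{Ad}. The algebra $\cA$ is free over $\cH$ \cite{MM}. There is an exact sequence of $\cA$-modules
$$0\longrightarrow I\otimes A(0)\longrightarrow\cA\otimes_\cH A(0)\longrightarrow A(0)\longrightarrow0,$$
where $I$ is the part of $\cA\otimes_\cH\F$ in positive degrees. It is concentrated in degrees $\geq3$, so $I\otimes A(0)$ is filtered by modules $\Sigma^jA(0)$ with $j\geq3$. Consider the exact sequence
\begin{multline}\label{eq: les}
\Ext_\cA^{s-1,t}(I\otimes A(0),\F)\to\Ext^{s,t}_\cA(A(0),\F)\\
\to\Ext_\cH^{s,t}(A(0),\F)\to\Ext_\cA^{s,t}(I\otimes A(0),\F).
\end{multline}
Induction on $s$ and Proposition \ref{prop: sub} show that $\Ext^{s,t}_\cA(A(0),\F)=0$ for $3s-t>2$. By (\ref{eq: ss}) and (\ref{eq: deg}), this is the vanishing statement.

For the non-vanishing statement it suffices to treat the retract $\GL_g(\Z)$ of $G_g$, where we recover the families of \cite{Wang}. The argument just given applies to $\cA_\Z$ with $\cH=A(1)$. The last term of (\ref{eq: les}) then vanishes for $3s-t\geq0$. All the classes (\ref{eq: chart}) and their translates have $0\leq3s-t\leq2$. So they lift to classes on the diagonal $e=g$ of the spectral sequence (\ref{eq: ss}) for $\GL_g(\Z)$.

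These lifts cannot be hit by a differential, since its source would have $e<g$. They cannot support one, since its target would have $3s-t\geq3$. So they survive. They lie in genus $g=t$ and homological degree $k=t-s$, that is, at
$$(g,k)=(0,0),\ (2,1),\ (3,2),\ (4,2),\ (5,3),\ (7,4)$$
and the translates of these by multiples of $(12,8)$. In each case $k=\lceil\frac13(2g-2)\rceil$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sub: end}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Kupers, Miller and Patzt \cite{KMP} proved that
$$H_k(\GL_g(\Z),\GL_{g-1}(\Z);\Z[\tfrac12])=0\quad\text{for }k<g;$$
see also the main theorem of \cite{BMS}. By (\ref{eq: G}), the same holds for $G_g$. The homology of $G_g$ is finitely generated in each degree. Together with Theorem \ref{thm: G}, this shows that $(\mathbf G/\sigma)(g)$ is $c(g)$-connective, where
$$c(g)=\lceil\tfrac13(2g-2)\rceil\ \text{ over }\Z,\qquad c(g)=g\ \text{ over }\Z[\tfrac12].$$
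We treat the two coefficient rings together. In both cases $c(g-j)+j\geq c(g)$ for $0\leq j\leq g$.

We claim that $(\mathbf R/\sigma)(g)$ is $c(g)$-connective. Suppose this is known in smaller genus. By Corollary \ref{cor: compare}, the cofibre of
$$(\mathbf R/\sigma)(g)\longrightarrow(\mathbf G/\sigma)(g)$$
is $(c(g)+1)$-connective. The claim follows, and this map is surjective on $H_{c(g)}$.

Let $g$ be as in part (c), and work over $\Z$. Then $H_{c(g)}(G_g,G_{g-1};\Z)\otimes\F_2=H_{c(g)}(G_g,G_{g-1};\F_2)$, which is non-zero by Theorem \ref{thm: G}. Since $g\geq2$, the complex $(\mathbf R/\sigma)(g)$ computes the relative homology in (c). This proves (c).

By Corollary \ref{cor: compare} again, $(\mathbf N/\sigma)(g')$ is $c(g')$-connective for every $g'$. Take $g'=g(\V(M_g))\geq g$. Parts (a) and (b) are trivial for $k=0$. If some $k\geq1$ lies in the stated range, then $H_1((\mathbf N/\sigma)(g'))=0$. So $\sigma$ is injective on the components of $\cN$ of genus $g'-1$. The homology of the pair $(\BDiff(M_g)^\partial,\BDiff(M_{g-1})^\partial)$ is then a direct summand of the homology of $(\mathbf N/\sigma)(g')$. This proves (a) and (b).
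\end{proof}

\begin{thebibliography}{GKRW}

\bibitem[Ad]{Ad} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).

\bibitem[BMS]{BMS} C. Bernard, J. Miller and R. J. Sroka, \emph{Partial bases and homological stability of $\GL_n(R)$ revisited}, arXiv:2405.09998.

\bibitem[Ce]{Ce} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).

\bibitem[Ch]{Ch} R. Charney, \emph{Homology stability for $\GL_n$ of a Dedekind domain}, Invent. Math. 56 (1980).

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).

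\bibitem[HQ]{HQ} A. Hatcher and F. Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans. Amer. Math. Soc. 200 (1974).

\bibitem[KMP]{KMP} A. Kupers, J. Miller and P. Patzt, \emph{Improved homological stability for certain general linear groups}, Proc. London Math. Soc. 125 (2022).

\bibitem[LK]{LK} E. Looijenga and W. van der Kallen, \emph{Spherical complexes attached to symplectic lattices}, Geom. Dedicata 152 (2011).

\bibitem[MPP]{MPP} J. Miller, P. Patzt and D. Petersen, \emph{Representation stability, secondary stability, and polynomial functors}, arXiv:1910.05574.

\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[Pe13]{Pe13} N. Perlmutter, \emph{Homological stability for moduli spaces of odd dimensional manifolds}, arXiv:1311.5648.

\bibitem[Pe16]{Pe16} N. Perlmutter, \emph{Homological stability for the moduli spaces of products of spheres}, Trans. Amer. Math. Soc. 368 (2016), arXiv:1408.1903.

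\bibitem[Pr]{Pr} S. Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. 152 (1970).

\bibitem[RW]{RW} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem[Si]{Si} I. Sierra, \emph{Homological stability of diffeomorphism groups of high dimensional manifolds via $E_k$-algebras}, arXiv:2209.10243.

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Classification problems in differential topology. I. Classification of handlebodies}, Topology 2 (1963).

\bibitem[Wang]{Wang} K. Wang, \emph{Periodic families in the homology of $\GL_n(\F_2)$}, arXiv:2601.12431.

\bibitem[We]{We} R. Wells, \emph{Modifying intersections}, Illinois J. Math. 11 (1967).

\end{thebibliography}

\end{document}
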